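\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sL}{\mathsf L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
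\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\sloppy
\title[A categorical form of the $X=K$ phenomenon]{Howe duality for classical current algebras and a categorical form of the $X=K$ phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We lift the $X=K$ identities of Gerber, Ion, Lecouvey and Lenart from polynomials to modules and to categories. For each classical affine type other than $A_{n-1}^{(1)}$, including $B_n^{(1)}$ and $D_n^{(1)}$, and in each rank $n\geq2$, we construct an exact functor from equivariant sheaves on a space of matrices for the Howe dual group to graded modules over the current algebra. It induces an equivalence between a Serre quotient of the first category and a layer of the second. It also sends the sections of a homogeneous bundle on a Springer-type variety to a local Weyl module. Graded multiplicities in this isomorphism give the $X=K$ identities.
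\end{abstract}
\maketitle

\section*{Introduction}

The Kostka--Foulkes polynomials $K_{\la,\mu}(q)$ of a simple group are graded multiplicities in the sections of a line bundle on the Springer resolution \cite{Bry,Broer}. The one-dimensional sums $X_{\la,\mu}(q)$ count highest weight vertices in tensor products of Kirillov--Reshetikhin crystals according to their energy. For column crystals they are graded multiplicities too, now in the local Weyl modules of a current algebra \cite{CI,LNSSS}. An $X=K$ identity therefore says that two modules of very different origin have the same graded multiplicities.

The first such identity is due to Nakayashiki and Yamada in type $A$ \cite{NY}. Other types were treated in large rank by Lecouvey, Okado and Shimozono \cite{LOS} and by Choi, Kim and Lee \cite{CKL}. Gerber, Ion, Lecouvey and Lenart \cite{GILL} removed the condition on the rank. Using Koornwinder polynomials, they proved
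\begin{equation}\label{XK}
X_{\la,\mu}(q)=K_{\widehat\la,\widehat\mu}(q),\qquad \widehat\la=(n-\la'_m,\dots,n-\la'_1),
\end{equation}
for partitions in the rectangle $(m^n)$, outside the types $B_n^{(1)}$ and $D_n^{(1)}$. The right side belongs to a Howe dual root system of rank $m$, and may involve unequal parameters, shifts and signs.

In this paper we show that \eqref{XK} comes from a functor. Let $\fk$ be the current algebra of one of the types in Table~\ref{table}, and let $\g$ be its degree zero part. Let $H$ be the group of the table, acting on a space $U$ of any dimension $M\ge1$, and put $a=M/2$. On one side, $\cC_a$ is the category of graded $\fk$-modules whose $\g$-constituents $V(\la)$ have $\la_1\in a-\Z_{\geq0}$. On the other side, $\cD$ is the category of graded $H$-equivariant modules over $\C[\fz]$, or over a Clifford algebra on $\fz$ when the last column of the table is not empty. We construct an exact functor $F:\cD\to\cC_a$ with the following properties.
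\begin{enumerate}
\item[(A)] It induces an equivalence
$\cD/\cD'\simeq\cC_a/\cC_{a-1}$, where $\cD'$ is an explicit Serre subcategory. Every indecomposable finite-dimensional graded $\fk$-module is in the image of $F$ for a suitable $M$ (Theorem~\ref{thmA}).
\item[(B)] Every local Weyl module $W(\mu)$ in $\cC_a$ is isomorphic to $F(\Gamma_\mu)$, where $\Gamma_\mu$ is the space of sections of an explicit bundle on a flag variety of $H$. The higher cohomology of this bundle vanishes (Theorem~\ref{thmB}).
\end{enumerate}
The quotient by $\cC_{a-1}$ cannot be omitted in (A); see Remark~\ref{sharp}.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{llllll}
\hline
Affine type & $\g$ & $H$ & $\fz$ & $(\sigma,\eta)$ & Extra vectors\\ \hline
$C_n^{(1)}$ & $\mathfrak{sp}_{2n}$ & $Sp(U)$ & $\bigwedge^2U$ & $(-,+)$ & \\
$A_{2n-1}^{(2)}$ & $\mathfrak{sp}_{2n}$ & $Sp(U)$ & $\mathfrak{sp}(U)$ & $(-,-)$ & \\
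$A_{2n}^{(2)}$ & $\mathfrak{sp}_{2n}$ & $Sp(U)$ & $\mathfrak{sp}(U)$ & $(-,-)$ & $v_*$\\
$A_{2n}^{(2,\dagger)}$ & $\mathfrak{so}_{2n+1}$ & $O(U)$ & $\mathfrak{so}(U)$ & $(+,-)$ & $v_0$\\
$D_{n+1}^{(2)}$ & $\mathfrak{so}_{2n+1}$ & $O(U)$ & $S^2U$ & $(+,+)$ & $v_0,v_*$\\ \hline
$A_{2n-1}^{(2,\dagger)}$ & $\mathfrak{so}_{2n}$ & $O(U)$ & $\mathfrak{so}(U)$ & $(+,-)$ & \\
$D_n^{(1)}$ & $\mathfrak{so}_{2n}$ & $O(U)$ & $S^2U$ & $(+,+)$ & \\
$B_n^{(1)}$ & $\mathfrak{so}_{2n+1}$ & $O(U)$ & $S^2U$ & $(+,+)$ & $v_0$\\
$B_n^{(1,\dagger)}$ & $\mathfrak{so}_{2n}$ & $O(U)$ & $S^2U$ & $(+,+)$ & $v_*$\\ \hline\\[-2ex]
\end{tabular}
\caption{Current algebras and their Howe duals. As in \cite{GILL}, a dagger reverses the labeling of the Dynkin diagram.}\label{table}
\end{table}

These results relate to earlier work as follows.
\begin{enumerate}
\item The identities of \cite{GILL} are obtained by taking graded multiplicities in (B). We also cover the types left out there, and all dominant weights, including spin weights. The unequal parameters become degrees of generators of a Clifford algebra, and the sign in type $D_{n+1}^{(2)}$ comes from the second component of $O(U)$. We quote from the literature the fact that one-dimensional sums are multiplicities in Weyl modules.
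\item The model for (A) is in type $A$, which we leave aside. Cautis and Kamnitzer \cite{CK} use skew Howe duality to relate loop algebras of $\mathfrak{gl}_m$ to equivariant modules over the coordinate ring of $SL_n$. Other type $A$ links between current algebras, Howe duality and line bundles on $T^*(G/B)$ appear in \cite{FKM,Kato}.
\item When $\fz$ is the Lie algebra of $H$ and there is no Clifford algebra, the vanishing in (B) is due to Broer \cite{Broer}; see \cite{Pan} for other representations. Our weight estimates follow the pattern used for quasi-exceptional sets in \cite{Bez}.
\end{enumerate}

The proofs do not use Koornwinder polynomials. We describe the invariants of a Clifford algebra by the method of Procesi \cite{Pro}. The main step is then to show that the relations given by the second fundamental theorem are forced by integrability, once the rank has been raised by two.

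Section~\ref{s1} sets up the functor. Section~\ref{s2} contains the invariant theory. We prove (A) in Section~\ref{s3}, and (B) in Section~\ref{s4}, where we also recover \eqref{XK}. Section~\ref{s5} gives examples and Section~\ref{s6} lists two questions.

\section{Background on current algebras and Howe duality}\label{s1}

\subsection{Classical current algebras}
Fix a row of Table~\ref{table}, with its signs $\sigma$ and $\eta$. Let $\mathcal L$ be the free $\C[t]$-module with basis $v_{\pm1},\dots,v_{\pm n}$ and the extra vectors. We give it the form which is $\C[t]$-linear in the second variable, satisfies $\langle tx,y\rangle=\eta t\langle x,y\rangle$, and has the following nonzero values on the basis:
\[
\langle v_{-i},v_i\rangle=1,\quad \langle v_i,v_{-i}\rangle=\sigma\quad(1\le i\le n),\qquad
\langle v_0,v_0\rangle=1,\qquad\langle v_*,v_*\rangle=t.
\]
Let $\fu_n$ be the Lie algebra of $\C[t]$-linear endomorphisms that are skew for this form. It is spanned by the maps $x\wedge y:z\mapsto\langle y,z\rangle x-\sigma\langle x,z\rangle y$, subject only to $\C$-bilinearity and
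\begin{equation}\label{wedge}
y\wedge x=-\sigma\,x\wedge y,\qquad tx\wedge y=\eta\,x\wedge ty.
\end{equation}
Put $d=2$ if $v_*$ is present and $d=1$ otherwise. We grade by $\deg t=d$, $\deg v_*=1$ and $\deg v_i=0$.

The \emph{current algebra} $\fk=\fk_n$ is the traceless part of $\fu_n$. This is the usual matrix realization of the maximal parabolic subalgebra at the node $0$ of the affine Lie algebra, without the center and the scaling element. The algebra $\fu_n$ is the direct sum of $\fk_n$ and the span of the central elements $t^k\,\mathrm{Id}$ with $\eta^k=-1$. The degree zero part is $\g=\g_n$. We write $V(\la)$ for its simple modules and $\rho$ for its half-sum of positive roots. A module is \emph{integrable} if it is a sum of finite-dimensional $\g$-modules.

Put $h_i(k)=t^kv_i\wedge v_{-i}$. The $h_i=h_i(0)$ form the basis of the Cartan subalgebra dual to $\eps_1,\dots,\eps_n$. The signs of the eigenvalues of $\operatorname{ad}h_1$ give a decomposition
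\[
\fu_n=\fn^-\oplus\fl\oplus\fn^+,\qquad \fl=\fu_{n-1}\oplus\bigoplus_{k\ge0}\C h_1(k).
\]
Here $\fu_{n-1}$ is obtained by omitting $v_{\pm1}$, and the $h_1(k)$ are central in $\fl$. We write $\mathbf U(\cdot)$ for enveloping algebras.

\subsection{The Clifford algebra of a generic matrix}
Let $U$ have dimension $M\geq1$ and a nondegenerate form with $(u,u')=\sigma(u',u)$. Let $H$ be its isometry group, and put $a=M/2$ and $m=\lfloor a\rfloor$. Let
\[
\fz=\{Z\in\End U\mid (Zu,u')=\eta(u,Zu')\},\qquad R=\C[\fz].
\]
From now on $Z$ is the generic element of $\fz$, and $z(u,u')=(u,Zu')\in R$ has degree $d$. Letting $t$ act on $U\otimes R$ by $Z$, we form the $R$-module $\mathcal L\otimes_{\C[t]}(U\otimes R)$. Its Clifford algebra $\sC_n$ over $R$ has generators $\psi(x,u)$, with $\psi(tx,u)=\psi(x,Zu)$ and
\begin{equation}\label{cliff}
\psi(x,u)\psi(y,u')+\psi(y,u')\psi(x,u)=\bigl(u,\langle x,y\rangle(Z)\,u'\bigr).
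\end{equation}
Choose bases of $U$ with $(u^b,u_c)=\delta_{bc}$, and put
\[
J(x\wedge y)=\tfrac12\sum_b\,[\psi(x,u_b),\psi(y,u^b)].
\]
This respects \eqref{wedge}. By \eqref{cliff} we have $[J(\xi),\psi(x,u)]=\psi(\xi x,u)$, so $J$ is a graded Lie algebra homomorphism from $\fu_n$ to $\sC_n^H$. The same relation shows that
\begin{equation}\label{vac}
J(h_i(k))\ \text{ acts as }\ \tfrac12\tr Z^k\ \text{ on any vector killed by }\psi(v_i,U).
\end{equation}
Note that $\tr Z^k=0$ when $\eta^k=-1$. Let
\[
\cU_n=\mathbf U(\fu_n)\otimes\C[p_k\mid k\geq0,\ \eta^k=1],
\]
with the convention $p_k=0$ when $\eta^k=-1$. We extend $J$ to a homomorphism $\phi_U:\cU_n\to\sC_n^H$ by $p_k\mapsto\tr Z^k$.

\subsection{The Howe functor}
The $\psi(v_{\pm i},u)$ generate the endomorphism algebra of the Fock space $S_n=\bigwedge(U^{\oplus n})$, where the $\psi(v_{-i},u)$ are the creation operators. Let $\pi$ be the parity operator of $S_n$. When the corresponding vectors are present, put $\gamma(u)=\pi\psi(v_0,u)$ and $Q(u)=\pi\psi(v_*,u)$. Then
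\[
\sC_n=\End(S_n)\otimes\sA,
\]
where $\sA$ is generated by $R$, the $\gamma(u)$ and the $Q(u)$, and does not depend on $n$. The anticommutators are
\[
\{\gamma(u),\gamma(u')\}=(u,u'),\qquad\{Q(u),Q(u')\}=z(u,u'),\qquad\{\gamma(u),Q(u')\}=0.
\]
The $\gamma(u)$ generate the degree zero part $\sA_0$. Let $\sB$ be the subalgebra generated by $R$ and the $Q(u)$, so that $\sA=\sB\otimes\sA_0$ as vector spaces.

Let $\cD$ be the category of graded $H$-equivariant $\sA$-modules. Let $\Pi_a$ be the set of dominant weights of $\g$ with $\la_1\in a-\Z_{\ge0}$. Let $\cC_a$ be the category of graded $\fk$-modules that are sums of $\g$-modules $V(\la)$ with $\la\in\Pi_a$. The \emph{Howe functor} is
\[
F=F_n:\cD\to\cC_a,\qquad F(E)=(S_n\otimes E)^H.
\]
It is represented by the finitely generated projective object $\sA\otimes S_n^*$ and its shifts. The opposite endomorphism algebra of this object is $\sC_n^H$. Hence
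\begin{equation}\label{morita}
F_n\ \text{ identifies }\ \cD/\ker F_n\ \text{ with the category of graded }\sC_n^H\text{-modules.}
\end{equation}

An object of $\cD$ is a direct sum of simple equivariant $\sA_0$-modules, which we call its \emph{constituents}. They are labeled as follows. If $v_0$ is absent, put $\varpi=0$ and $E^\flat=E$. If $v_0$ is present, put $\varpi=(\frac12,\dots,\frac12)\in\mathbb Q^m$, fix a simple $\sA_0$-module $\Sigma$, and put $E^\flat=\Hom_{\sA_0}(\Sigma,E)$. This is a module over $\mathrm{Spin}(U)$. The functor $\flat$ is exact and commutes with induction from parabolic subgroups. It kills no nonzero equivariant module, because $-1\in H$ exchanges the two simple $\sA_0$-modules when $M$ is odd.

For $Y$ simple, $Y^\flat$ has one highest weight, or two that differ by the sign change $\iota$ of the last coordinate. Let $\nu(Y)$ be the one with nonnegative coordinates. Classical skew Howe duality \cite{Has,Howe} reads as follows.

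\begin{theorem}\label{howe}
For $Y$ simple, $F(Y)\neq0$ if and only if all coordinates of $\nu(Y)-\varpi$ are at most $n$. These $Y$ can be indexed as $Y_\la$, $\la\in\Pi_a$, with $F(Y_\la)=V(\la)$. Moreover
\[
\nu(Y_\la)=\widehat\la+\varpi,\qquad \widehat\la_j=\#\{i\mid |\la_i|\le a-j\}\quad(1\le j\le m).
\]
\end{theorem}

For $M$ even and $\la$ a partition, $\widehat\la$ is as in \eqref{XK}. Let $\rho_H$ be the half-sum of positive roots of $H$. The absolute values of the coordinates of $\la+\rho$ and of $\nu(Y_\la)+\rho_H$ together fill a set which does not depend on $\la$. Thus, for the Euclidean norm,
\begin{equation}\label{casimir}
\|\la+\rho\|^2+\|\nu(Y_\la)+\rho_H\|^2\quad\text{is independent of }\la\in\Pi_a.
\end{equation}

\subsection{Local Weyl modules}
\begin{definition}
The \emph{local Weyl module} $W(\mu)$ is the largest graded quotient of $\mathbf U(\fk)\otimes_{\mathbf U(\g)}V(\mu)$ in which every $V(\la)$ occurring in positive degree satisfies $\|\la+\rho\|<\|\mu+\rho\|$.
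\end{definition}

If $\la\neq\mu$ are dominant and $\la-\mu$ is in the real cone spanned by the positive roots of $\g$, then $\|\la+\rho\|>\|\mu+\rho\|$. It follows that
\begin{equation}\label{weylrel}
\begin{gathered}
\text{the highest weight generator of $W(\mu)$ is killed by every element of $\fk$}\\
\text{of positive degree whose weight lies in this cone.}
\end{gathered}
\end{equation}
In the types without a dagger, each nonzero weight of $\fk$ is proportional to a root of $\g$. By the PBW theorem, the relations \eqref{weylrel} then imply the condition in the definition. So in these types $W(\mu)$ is the usual local Weyl module of \cite{CI}.

\section{Invariants of the Clifford algebra}\label{s2}

In this section we determine the image and the kernel of $\phi_U$. The space $U$ varies, with $\sigma$ fixed.

A \emph{word} $w$ is a formal product of letters $z(\bullet,\bullet)$ and $\psi(v,\bullet)$, where $v$ is a basis vector of $\mathcal L$. If it has $2s$ slots $\bullet$, it defines an equivariant map $w_U:U^{\otimes2s}\to\sC_n$ for every $U$. Let $\mathcal M_s$ be the space spanned by the perfect matchings of the slots with oriented edges, where reversing an edge multiplies by $\sigma$. Placing $\sum_bu_b\otimes u^b$ on each edge gives a map $\theta\mapsto\theta_U$ from $\mathcal M_s$ to $(U^{\otimes2s})^H$.

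By the fundamental theorems of invariant theory \cite{Weyl}, this map is onto, and its kernel is spanned by the following \emph{basic relations} for $M$. Put $\kappa=M+1$ if $\sigma=1$, and $\kappa=m+1$ if $\sigma=-1$. Choose $2\kappa$ distinguished slots. On them, take the signed sum of matchings which forms a $\kappa\times\kappa$ determinant if $\sigma=1$, or a Pfaffian if $\sigma=-1$. On the other slots take any matching.

\begin{proposition}\label{inv}
\begin{enumerate}
\item For each word $w$ and each $\theta\in\mathcal M_s$, there is a unique $[w,\theta]\in\cU_n$ such that $\phi_U[w,\theta]=w_U(\theta_U)$ for all $U$.
\item The map $\phi_U:\cU_n\to\sC_n^H$ is onto. Its kernel is spanned by $(p_0-M)\cU_n$ and the $[w,\theta]$ with $\theta$ a basic relation for $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
A matching divides the letters of $w$ into cycles of letters $z$, and paths which join two letters $\psi$ through letters $z$. A cycle of length $k$ evaluates to $\pm\tr Z^k$. Consider a path through $k$ letters $z$ whose two ends are adjacent in $w$. It evaluates to $\pm\sum_b\psi(t^kv,u_b)\psi(v',u^b)$, which differs from $\pm J(t^kv\wedge v')$ by a multiple of the trace of a power of $Z$.

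The ends of each path can be made adjacent by \eqref{cliff}. In the correction terms, two letters $\psi$ are replaced by a letter $z$ or by the form of $U$. The latter splices two edges, or closes a loop of value $\pm\tr Z^0$. None of these steps depends on $U$. Induction on the number of letters $\psi$ proves that $[w,\theta]$ exists.

Filter $\sC_n$ by the number of letters $\psi$. Filter $\cU_n$ by placing $\fu_n$ in degree $2$ and the $p_k$ in degree $0$. Let $\mathbf V$ be the $\C$-span of the basis of $\mathcal L$. The associated graded algebra of $\sC_n$ is $\bigwedge(\mathbf V\otimes U)\otimes R$. Its component with $2j$ letters $\psi$ and $l$ letters $z$ is the space of coinvariants
\[
\bigl(\mathbf V^{\otimes2j}\otimes U^{\otimes(2j+2l)}\bigr)_G,\qquad G=\mathfrak S_{2j}\times(\mathfrak S_2\wr\mathfrak S_l).
\]
Here the action is twisted by the sign of $\mathfrak S_{2j}$, and by $\sigma\eta$ for each flip of a letter $z$.

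Now consider $\bigoplus_{j,l}(\mathbf V^{\otimes2j}\otimes\mathcal M_{j+l})_G$. It is the symmetric algebra on the paths and cycles, taken modulo reversal. Reversal multiplies a path through $k$ letters $z$ by $-\sigma\eta^k$, and a cycle of length $k$ by $\eta^k$. By \eqref{wedge}, this algebra is $\mathrm{Sym}(\fu_n)\otimes\C[p_k\mid k>0]$, the associated graded algebra of $\cU_n/(p_0-M)$. Under this identification $[w,\theta]$ has the class of $(w,\theta)$ as its leading term, and the graded map of $\phi_U$ is induced by $\theta\mapsto\theta_U$.

Taking $G$-coinvariants and taking $H$-invariants are exact functors. So the graded map is onto, and its kernel is spanned by the leading terms of the $[w,\theta]$ with $\theta$ basic. Induction on the filtration gives (2).

For fixed $j,l$ there are no basic relations once $M$ is large. A nonzero element of $\cU_n$ remains nonzero modulo $p_0-M$ for all but finitely many $M$. Hence
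\begin{equation}\label{sep}
\textstyle\bigcap_U\ker\phi_U=0,
\end{equation}
which gives the uniqueness in (1).
\end{proof}

\section{Howe duality as an equivalence of categories}\label{s3}

\subsection{Duality and main theorem}
Let $\cD'=\ker F_{n-1}$. By Theorem~\ref{howe}, it consists of the modules with no constituent $Y_\la$ such that $\la_1=a$.

\begin{theorem}\label{thmA}
Fix any type in Table~\ref{table} and $n\ge2$.
\begin{enumerate}
\item For every $M\ge1$, the functor $F$ induces an equivalence of abelian categories
\[
\cD/\cD'\ \xrightarrow{\ \sim\ }\ \cC_a/\cC_{a-1}.
\]
\item Let $X\in\cC_b$ be concentrated in degrees $0,\dots,D$. If $a\in b+\Z$ and $a\ge b+2D$, then $X\cong F(E)$ for some $E\in\cD$ killed by all $\tr Z^k$ with $k>0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{sharp}
The functor $\cD/\ker F\to\cC_a$ is not an equivalence in general. In type $C_n^{(1)}$ with $M=2$, we have $\sA=\C[z]$ with $H$ acting trivially. The object $Y_0\otimes\C[z]/(z^2)$ is indecomposable in $\cD/\ker F$. Its image is a direct sum of two trivial $\fk$-modules.
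\end{remark}

\subsection{Raising the rank}
For the rest of this section $M$ is fixed, and $p_0$ acts as $M$ on every $\cU_n$-module.

Let $Y$ be a $\cU_{n-1}$-module. Let $h_1(k)$ act on it by $p_k/2$ and $\fn^+$ by zero, and put
\[
\mathsf I(Y)=\mathbf U(\fu_n)\otimes_{\mathbf U(\fl\oplus\fn^+)}Y.
\]
This is a $\cU_n$-module, in which $Y$ is the eigenspace $h_1=a$. Let $\sL(Y)$ be its quotient by the largest submodule meeting $Y$ trivially. By the PBW theorem, a vector of $h_1$-weight $a-j$ vanishes in $\sL(Y)$ if and only if it is killed by every element of $\mathbf U(\fn^+)$ of $h_1$-weight $j$.

\begin{lemma}\label{raise}
Let $n\ge2$, and let $X$ be an integrable $\cU_n$-module whose $h_1$-weights lie in $b-\Z_{\ge0}$, where $b\in a-\Z_{\ge0}$. The $\cU_{n+1}$-module $\sL(X)$ is integrable in each of the following cases.
\begin{enumerate}
\item[(a)] $X$ is generated by its eigenspace $h_1=b$, and $2h_1(k)=p_k$ on this space for all $k>0$.
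\item[(b)] $X$ is graded and concentrated in degrees $0,\dots,D$, the $p_k$ with $k>0$ act by zero, and $a\geq b+2D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the indices of $\fu_{n+1}$, so the element $h_1$ of the statement becomes $h_2$. Put $e(k)=t^kv_1\wedge v_{-2}$ and $f=v_2\wedge v_{-1}$. They lie in a copy of $\mathfrak{sl}_2[t]$ whose diagonal part is spanned by the $h_1(k)-h_2(k)$. The Chevalley generators of $\g_{n+1}$ are $e(0)$, $f$ and those of $\g_n$. All are locally $\operatorname{ad}$-nilpotent on $\cU_{n+1}$, and all except $f$ are locally nilpotent on $X$. So it suffices to show that $f$ is nilpotent in $\sL(X)$ on each vector $x$ in a generating set of $X$.

(a) Take $x$ of $h_2$-weight $b$, and put $j=a-b+1$. Let $u$ be a product of root vectors of $\fn^+$, of total $h_1$-weight $j$. Every root vector of $\fn^+$ has nonnegative $(h_1+h_2)$-weight, and only the $e(k)$ have weight zero. The vector $f^jx$ has $(h_1+h_2)$-weight $a+b$, which is the maximum on $X$. Hence $uf^jx=0$ unless $u$ is a product of elements $e(k)$.

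In that case we compute in $\mathfrak{sl}_2[t]$. The vector $x$ is killed by all $e(k)$, and by $h_1(k)-h_2(k)$ for $k>0$. It has weight $j-1$. So $uf^jx=cx$, where the scalar $c$ can be computed in the $j$-dimensional evaluation module at $t=0$. There $f^j$ acts by zero, so $c=0$. Thus $f^jx=0$ in $\sL(X)$.

(b) Take a $\g_n$-highest weight vector $x$, of $h_2$-weight $b'\le b$, and put $j=a-b'+1>2D$. Then $f^jx$ is a $\g_{n+1}$-highest weight vector of $\mathsf I(X)$. Let $u$ be a PBW monomial in $\fn^+$ of $h_1$-weight $j$, with its factors of degree zero on the right. If it has such a factor, then $uf^jx=0$. Otherwise $u$ has at least $j/2$ factors, all of positive degree. Then $\deg u>D$, and again $uf^jx=0$.
\end{proof}

The next proposition is the main step.

\begin{proposition}\label{key}
Let $n\ge2$, and let $Y$ be a $\cU_{n-1}$-module such that $\sL(Y)$ is integrable. Then the action on $Y$ factors through $\phi_U:\cU_{n-1}\to\sC_{n-1}^H$.
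\end{proposition}

\begin{proof}
By Lemma~\ref{raise}(a), the $\cU_{n+1}$-module $\sL(\sL(Y))$ is integrable. Its $h_1$-weights are at most $a$, hence at least $-a$. It contains $Y$ as the subspace $h_1=h_2=a$.

Let $I$ be the left ideal of $\cU_{n+1}$ generated by the elements $2h_i(k)-p_k$, for $i=1,2$ and $k\geq0$, and by the root vectors of weight $\beta$ with $(\beta_1,\beta_2)$ lexicographically positive. It kills $Y$. By the PBW theorem, every element commuting with $h_1$ and $h_2$ is congruent modulo $I$ to an element of $\cU_{n-1}$.

Let $\widetilde U$ be an auxiliary space of any dimension. In the module $S_{n+1}\otimes\sA$ built from $\widetilde U$, let $\Omega=S_{n-1}\otimes\sA$ be the subspace killed by $\psi(v_1,\widetilde U)$ and $\psi(v_2,\widetilde U)$. The algebra $\sC_{n-1}$ acts faithfully on $\Omega$. By \eqref{vac} and a comparison of weights, $\phi_{\widetilde U}(I)$ kills $\Omega$.

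By Proposition~\ref{inv}, we must show that $[w,\theta]Y=0$ for each basic relation $\theta$ for $M$. Put
\[
\begin{array}{lll}
g=v_{-1}\wedge v_{-2},&(i_1,\dots,i_{2\kappa})=(1^\kappa,2^\kappa)&\text{if }\sigma=1,\\
g=v_{-1}\wedge v_{-1},&(i_1,\dots,i_{2\kappa})=(1^{2\kappa})&\text{if }\sigma=-1.
\end{array}
\]
In both cases $g^\kappa$ lowers the $h_1$-weight by more than $2a$. Therefore $g^\kappa Y=0$.

Append the letters $\psi(v_{i_1},\bullet)\cdots\psi(v_{i_{2\kappa}},\bullet)$ on the right of $w$. Match their slots with the $2\kappa$ distinguished slots of $\theta$, and keep the matching of $\theta$ on the other slots. Proposition~\ref{inv}(1) turns this into an element $\xi\in\cU_{n+1}$. By \eqref{sep}, $\xi g^\kappa$ commutes with $h_1$ and $h_2$. So $\xi g^\kappa\equiv\xi'\pmod I$ for some $\xi'\in\cU_{n-1}$.

For $y_1,\dots,y_{2\kappa}\in\widetilde U$, relation \eqref{cliff} shows that $\psi(v_{i_1},y_1)\cdots\psi(v_{i_{2\kappa}},y_{2\kappa})J(g)^\kappa$ acts on $\Omega$ by the scalar
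\[
\pm\kappa!\,\det\bigl((y_i,y_{\kappa+j})\bigr)_{i,j\le\kappa}\quad(\sigma=1),\qquad
\pm2^\kappa\kappa!\,\operatorname{Pf}\bigl((y_i,y_j)\bigr)_{i,j\le2\kappa}\quad(\sigma=-1).
\]
Contracting with the distinguished slots, we find that $\xi g^\kappa$ acts on $\Omega$ as $c\,w_{\widetilde U}(\theta_{\widetilde U})$, where $c\ne0$ is independent of $\widetilde U$. Thus $\phi_{\widetilde U}(\xi')=c\,\phi_{\widetilde U}[w,\theta]$ for all $\widetilde U$, and $\xi'=c[w,\theta]$ by \eqref{sep}. Finally,
\[
c[w,\theta]Y=\xi g^\kappa Y=0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
Let $\cS$ be the quotient of $\mathbf U(\fk_n)$ by the ideal generated by the annihilator of $\bigoplus_{\la\in\Pi_a}V(\la)$ in $\mathbf U(\g)$. Then $\cC_a$ is the category of graded $\cS$-modules. Let $\be\in\cS$ be the idempotent of degree zero which projects onto the eigenspace $h_1=a$. It kills exactly the modules in $\cC_{a-1}$. So $X\mapsto\be X$ identifies $\cC_a/\cC_{a-1}$ with the category of graded $\be\cS\be$-modules.

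The map $J$ factors through $\cS$. We have $\be\,\sC_n^H\be=\sC_{n-1}^H$ and $\be F_n(E)=F_{n-1}(E)$. In view of \eqref{morita}, part (1) will follow once we show that
\begin{equation}\label{corner}
\be\cS\be\longrightarrow\sC_{n-1}^H\quad\text{is an isomorphism.}
\end{equation}

Since $\fn^+\be=0$, the PBW theorem shows that $\be\cS\be$ is a quotient of $\mathbf U(\fl\cap\fk_n)$. The trace of $h_1(k)$ is $(1-\eta^k)t^k$. Hence $\fl\cap\fk_n$ maps isomorphically onto the quotient of $\fl$ by the $h_1(k)$ with $\eta^k=-1$. This identifies $\mathbf U(\fl\cap\fk_n)$ with $\cU_{n-1}$, with $2h_1(k)$ corresponding to $p_k$. By \eqref{vac}, the composite
\[
\cU_{n-1}\twoheadrightarrow\be\cS\be\longrightarrow\sC^H_{n-1}
\]
is $\phi_U$. So \eqref{corner} is onto.

Now take $Y=\be\cS\be$, viewed as a $\cU_{n-1}$-module. There is a surjection of $\fk_n$-modules $\mathsf I(Y)\to\cS\be$ which is the identity on $Y$. Its kernel meets $Y$ trivially and is stable under $\fn^+$, so it vanishes in $\sL(Y)$. Thus $\sL(Y)$ is a quotient of $\cS\be$, and is integrable. By Proposition~\ref{key}, $\ker\phi_U$ kills the regular module $\be\cS\be$. So \eqref{corner} is injective.

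For (2), let the elements $t^k\mathrm{Id}\in\fu_n$ and $p_k$, $k>0$, act on $X$ by zero. By Lemma~\ref{raise}(b), and Proposition~\ref{key} in rank $n+1$, $X$ is a graded $\sC_n^H$-module. Then $E=(\sA\otimes S_n^*)\otimes_{\sC_n^H}X$ has the required properties.\qed

\section{Local Weyl modules and the $X=K$ phenomenon}\label{s4}

\subsection{Springer-type modules}
Fix $\mu\in\Pi_a$ and put $\nu=\widehat\mu+\varpi$. In the first five types of Table~\ref{table}, put $r=m$. In the last four, let $r$ be the number of nonzero parts of $\widehat\mu$.

Choose a standard basis of $U$, consisting of vectors $u_{\pm1},\dots,u_{\pm m}$ of weights $\pm\eps_j$, and $u_0$ if $M$ is odd. Let $P\subset H$ be the stabilizer of the isotropic flag $U_i=\langle u_{-1},\dots,u_{-i}\rangle$, $1\le i\le r$. Let $U'$ be the span of the $u_j$ with $j=0$ or $|j|>r$. A prime will denote the objects attached to $U'$. The Levi factor of $P$ is $(\C^\times)^r\times H'$. We write $H'^\circ$ for the identity component of $H'$.

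\begin{lemma}\label{null}
There are commuting homogeneous elements $\tau_1,\dots,\tau_l\in\sB'$ of positive degree, fixed by $H'^\circ$ and fixed up to sign by $H'$, with the following properties. They form a regular sequence. The quotient $\mathcal N=\sB'/\sum\sB'\tau_i$ is such that $(\sA'_0\otimes\mathcal N)^{H'^\circ}$ is concentrated in degree zero.
\end{lemma}

\begin{proof}
In the first five types, $\sB'$ is $\C$ or $\C[Q(u_0)]$, and we take $\mathcal N=\C$. In type $A_{2n-1}^{(2,\dagger)}$ we take the basic invariants of $\mathfrak{so}(U')$ \cite{Kos}.

In the remaining types $Z'$ is a generic symmetric matrix. The coefficients of its characteristic polynomial form a regular sequence, since they cut out a point among the diagonal matrices. We take them as the $\tau_i$, with one change in type $B_n^{(1,\dagger)}$ when $U'\ne0$. There we replace $\det Z'$ by the antisymmetrized product of the $Q(u)$ over a basis of $U'$. Its square is a nonzero multiple of $\det Z'$, and $\sB'$ is free over $R'$, so the sequence is still regular.

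As an $H'$-module, $\sA'_0\otimes\sB'$ is $R'$ or $\bigwedge U'\otimes R'$. An $H'^\circ$-equivariant polynomial map from symmetric matrices to $\bigwedge^jU'$ is determined by its values on diagonal matrices. These values are fixed by the diagonal subgroup of $H'^\circ$, so they vanish for $0<j<\dim U'$. For $j=0$ and $j=\dim U'$, the map is a polynomial in the coefficients of the characteristic polynomial. Hence every invariant of positive degree vanishes in $\sA'_0\otimes\mathcal N$.
\end{proof}

Let $\zeta_1,\dots,\zeta_N$ be the following elements of $\sB$, in this order.
\begin{enumerate}
\item[(i)] The $z(u_{-i},u_j)$ with $1\le i\le r$, and $j=0$ or $|j|\ge i$. We omit $z(u_{-i},u_{-i})$ if it is zero or if $v_*$ is present.
\item[(ii)] The $Q(u_{-i})$ with $1\le i\le r$, if $v_*$ is present.
\item[(iii)] The elements $\tau_1,\dots,\tau_l$.
\end{enumerate}
The left ideal $\sum\sB\zeta_s$ is stable under $P$. Put $\cO=\sB/\sum\sB\zeta_s$.

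The Clifford algebra $\sB$ is free as a right module over the subalgebra generated by $\sB'$ and the $\zeta_s$. Modulo the central elements (i), this subalgebra is a skew polynomial ring over $\sB'$ in the elements (ii). Therefore the sequence is regular: right multiplication by $\zeta_{s+1}$ is well defined and injective on $\sB/(\sB\zeta_1+\dots+\sB\zeta_s)$. Also, as a module over the Levi factor,
\begin{equation}\label{levi}
\cO\cong\cO^+\otimes\mathcal N,
\end{equation}
where $\cO^+$ is spanned by ordered monomials in the remaining generators. Their weights are among the $\eps_i\pm\eps_j$ $(i<j)$, $\eps_i$ and $2\eps_i$, with $i\le r$.

Next we define a $P$-equivariant $\sA_0$-module $\cE_0$. If $v_0$ is present, put $\cE_0=\C_{\widehat\mu}\otimes\sA_0/\sA_0\gamma(U_r)$. Otherwise put $\cE_0=\C_{\widehat\mu}\otimes\chi$, where $\chi$ is the trivial or the determinant character of $H'$. In both cases the weights of $\cE_0^\flat$ are $(\nu_1,\dots,\nu_r,\pm\nu_{r+1},\dots,\pm\nu_m)$. By the Borel--Weil--Bott theorem, $\Ind_P^H\cE_0$ is simple of highest weight $\nu$, and the higher derived functors vanish. We choose $\chi$ so that $\Ind_P^H\cE_0=Y_\mu$; this choice accounts for the sign of $\mu_n$ when $\g=\mathfrak{so}_{2n}$. Finally put
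\[
\cE=\cO\otimes\cE_0,\qquad \Gamma_\mu=\Ind_P^H\cE\in\cD.
\]
The $\sA$-module $\cE$ is a quotient of $\sA\otimes_{\sA_0}\cE_0=\sB\otimes\cE_0$. Since $\cE_0$ is a $\Z/2$-graded Clifford module, the signs in the action of $\sA_0$ do not matter, and $\cE^\flat\cong\cO\otimes\cE_0^\flat$.

When $\sA=R$, the module $\Gamma_\mu$ is the space of sections of a line bundle on the scheme of pairs (isotropic flag, $Z\in\fz$) such that $ZU_i\subset U_{i-1}$ and $Z$ is nilpotent on $U_r^\perp/U_r$. In type $A_{2n-1}^{(2)}$ this is the Springer resolution of $Sp_{2m}$.

\begin{theorem}\label{thmB}
Fix any type in Table~\ref{table}, $n\ge2$, $M\geq1$ and $\mu\in\Pi_a$. Then $R^i\Ind_P^H\cE=0$ for $i>0$, and there is an isomorphism of graded $\fk$-modules
\[
W(\mu)\cong F(\Gamma_\mu).
\]
\end{theorem}

\subsection{Two estimates}
Call a simple equivariant $\sA_0$-module $Y$ \emph{large} if $\|\nu(Y)+\rho_H\|>\|\nu+\rho_H\|$. Call it \emph{small} if it is not large and $F(Y)\neq0$. Let $\mathsf W$ be the group of signed permutations of $m$ coordinates. By Bott's theorem, a Levi constituent of highest weight $\xi$ can contribute $Y$ to $R\Ind_P^H$ only if $\nu(Y)+\rho_H\in\mathsf W(\xi+\rho_H)$.

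\begin{lemma}\label{large}
Every constituent of $R^i\Ind_P^H\cE$ in positive degree is large.
\end{lemma}

\begin{proof}
Let $\xi$ be the highest weight of a Levi constituent of $\cE^\flat$ in positive degree. By \eqref{levi}, $\xi=\nu+\beta+\beta'$, where $\beta$ is a weight of $\cO^+$ and $\nu+\beta'$ is a highest weight of $\mathcal N\otimes\cE_0^\flat$. The vector $\beta'$ is supported on the last $m-r$ coordinates.

We may assume that $\beta'$ has nonnegative coordinates. Indeed, a negative coordinate can occur only in the last position, when $H'$ is a nontrivial even orthogonal group. In that case we apply $\iota$, which preserves $\rho_H$ and the set of weights of $\cO^+$.

If $\beta\ne0$, then $\beta+\beta'$ is nonzero in one of its first $r$ coordinates. If $\beta=0$, the constituent comes from a positive degree of $\mathcal N$, and Lemma~\ref{null} gives $\beta'\neq0$. So $\beta+\beta'\neq0$ in both cases. The coordinates of $\nu+\rho_H$ are nonnegative and weakly decreasing, so $(\beta+\beta',\nu+\rho_H)\ge0$. Hence $\|\xi+\rho_H\|>\|\nu+\rho_H\|$.
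\end{proof}

\begin{lemma}\label{small}
Every constituent of the cohomology of $\sA_0\otimes^{\mathbb L}_{\sA}R\Ind_P^H\cE$ is small.
\end{lemma}

\begin{proof}
By the tensor identity, applied to the bar resolution, this complex is $R\Ind_P^H(\sA_0\otimes_\sA^{\mathbb L}\cE)$. It suffices to show that every weight $\xi$ of $\Tor^\sA_\bullet(\sA_0,\cE)^\flat$ satisfies
\begin{equation}\label{hull}
\xi+\rho_H\in\conv\mathsf W(\nu+\rho_H).
\end{equation}
Indeed, Bott's theorem then gives $\|\nu(Y)+\rho_H\|\le\|\nu+\rho_H\|$ and $\nu(Y)_1\le\nu_1$ for every constituent $Y$. The second inequality implies $F(Y)\ne0$ by Theorem~\ref{howe}.

Since the $\zeta_s$ are a regular sequence, iterated mapping cones give a free resolution of $\cO$, equivariant for the maximal torus, with generators indexed by the subsets of $\{\zeta_1,\dots,\zeta_N\}$. So $\xi$ is a weight of $\cE_0^\flat$ plus the sum of the weights of some distinct $\zeta_s$.

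The nonzero weights of the $\zeta_s$ are of two kinds. The first are negatives of pairwise distinct positive roots of $H$, of the form $\eps_i\pm\eps_j$ or $\eps_i$. The second are the weights $-c\,\eps_i$ for $i\le r$, where
\begin{equation}\label{cdef}
c=\begin{cases}0&\text{if }\sigma\eta=-1,\\ 1&\text{if $v_*$ is present,}\\ 2&\text{otherwise.}\end{cases}
\end{equation}
If $H$ is symplectic, $c\,\eps_i$ is $c/2$ times the root $2\eps_i$, which was not used in the first kind. If $H$ is orthogonal, then $c\le2\nu_i$ for $i\le r$. Indeed, $\nu_i\geq1$ in the last four types, $\nu_i\geq\frac12$ and $c=1$ in type $D_{n+1}^{(2)}$, and $c=0$ in type $A_{2n}^{(2,\dagger)}$.

In all cases we can therefore write $\xi+\rho_H=x+y$, where
\[
|x_i|\le\nu_i\ \text{ for all }i,\qquad y=\rho_H-\sum_{\alpha>0}s_\alpha\alpha\ \text{ with }0\le s_\alpha\le1.
\]
Then $x\in\conv\mathsf W\nu$. Also $y\in\conv\mathsf W\rho_H$, because $\rho_H$ minus a sum of distinct positive roots is a weight of the simple module of highest weight $\rho_H$. Both $\nu$ and $\rho_H$ are dominant for $\mathsf W$, so the sum of these two polytopes is $\conv\mathsf W(\nu+\rho_H)$. This proves \eqref{hull}.
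\end{proof}

\subsection{Proof of Theorem~\ref{thmB}}
\emph{Step 1: a presentation of $\Gamma_\mu$.} Let $i$ be maximal such that $E=R^i\Ind_P^H\cE$ is nonzero. Then $\sA_0\otimes_\sA E$ is the top cohomology of the complex in Lemma~\ref{small}, so its constituents are small. It is a nonzero quotient of $E$, by the graded Nakayama lemma. By Lemma~\ref{large} it lies in degree zero. But the degree zero part of $R\Ind_P^H\cE$ is $Y_\mu$, in cohomological degree $0$. Hence $i=0$, and $\Gamma_\mu$ is generated by $Y_\mu$.

Lemma~\ref{small} now applies to $\Tor_1^\sA(\sA_0,\Gamma_\mu)$. It shows that the kernel of $\sA\otimes_{\sA_0}Y_\mu\to\Gamma_\mu$ is generated by small constituents of positive degree. By \eqref{casimir}, these are of the form $Y_\la$ with $\|\la+\rho\|\ge\|\mu+\rho\|$.

\emph{Step 2: $W(\mu)$ is a quotient of $F(\Gamma_\mu)$.} Let the elements $t^k\mathrm{Id}\in\fu_n$ and $p_k$, $k>0$, act on $W(\mu)$ by zero. The weights of $\fn^+$ lie in the real cone spanned by the positive roots of $\g$. By \eqref{weylrel}, the generator $x$ of $W(\mu)$ is killed by $\fn^+$ and by the $h_1(k)$ with $k>0$. So the top $h_1$-eigenspace of $W(\mu)$ is $\mathbf U(\fl)x$, of weight $\mu_1$, and these $h_1(k)$ vanish on it.

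By Lemma~\ref{raise}(a), and Proposition~\ref{key} in rank $n+1$, $W(\mu)$ is a $\sC_n^H$-module. By \eqref{morita}, $W(\mu)=F(E)$ for some $E\in\cD$. This $E$ contains $Y_\mu$ in degree zero. By the definition of $W(\mu)$, it has no small constituent in positive degree. Step 1 gives a map $\Gamma_\mu\to E$. The resulting map $F(\Gamma_\mu)\to W(\mu)$ is bijective in degree zero, hence onto.

\emph{Step 3: $F(\Gamma_\mu)$ is a quotient of $W(\mu)$.} As $F(Y_\mu)\neq0$, the object $\sA\otimes_{\sA_0}Y_\mu$ is a direct summand of $\sA\otimes S_n^*$. So $F(\Gamma_\mu)$ is a quotient of the regular module $\sC_n^H$, and is generated by its degree zero part $V(\mu)$. By Lemma~\ref{large} and \eqref{casimir}, every $V(\la)$ in positive degree has $\|\la+\rho\|<\|\mu+\rho\|$.

In particular, central elements of positive degree kill $V(\mu)$, and so act by zero. By Proposition~\ref{inv}, $V(\mu)$ generates $F(\Gamma_\mu)$ over $\fk$. Thus $F(\Gamma_\mu)$ is a quotient of $W(\mu)$. The graded pieces are finite-dimensional, so the map of Step 2 is an isomorphism.\qed

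\subsection{Back to polynomials}
Let $[W(\mu):V(\la)]_q$ denote the graded multiplicity. In the types without a dagger, the graded character of $W(\mu)$ is the Macdonald polynomial $P_\mu(x;q,0)$ \cite[Theorem 4.2]{CI}. Hence $[W(\mu):V(\la)]_q$ is the one-dimensional sum $X_{\la,\mu}$ of the corresponding tensor product of column crystals, up to the normalization of $q$; see \cite{LNSSS} and \cite[\S2.5]{GILL}.

With $c$ as in \eqref{cdef}, define a partition function by
\[
\sum_\beta\mathcal P_q(\beta)e^\beta=\prod_{i<j}\frac1{(1-q^de^{\eps_i-\eps_j})(1-q^de^{\eps_i+\eps_j})}\ \prod_{i}\frac1{1-qe^{c\,\eps_i}},
\]
where the last product is omitted if $c=0$.

\begin{corollary}\label{cor}
For all $\la,\mu\in\Pi_a$, there is an isomorphism of graded spaces
\[
\Hom_\g(V(\la),W(\mu))\cong\Hom_{\sA_0,H}(Y_\la,\Gamma_\mu).
\]
If $M=2m$ and $r=m$, then
\begin{equation}\label{alt}
[W(\mu):V(\la)]_q=\sum_{\xi}\ \sum_{w\in W_H}\operatorname{sgn}(w)\,\mathcal P_q\bigl(w(\xi+\rho_H)-(\nu+\rho_H)\bigr).
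\end{equation}
Here $W_H$ is the Weyl group of $H^\circ$, and $\xi$ runs over the one or two highest weights of $Y_\la^\flat$.
\end{corollary}

\begin{proof}
The isomorphism follows from Theorems~\ref{howe} and~\ref{thmB}. If $M=2m$ and $r=m$, then $P$ is a Borel subgroup of $H^\circ$, and $\cO$ has graded character $\sum\mathcal P_q(\beta)e^\beta$. Since the higher cohomology vanishes, Frobenius reciprocity and Bott's theorem give \eqref{alt}.
\end{proof}

For other values of $M$ and $r$, Bott's theorem applies in the same way, using
$\operatorname{ch}\cO=\operatorname{ch}\sB\cdot\prod_s(1-q^{\deg\zeta_s}e^{\operatorname{wt}\zeta_s})$.

We now compare \eqref{alt} with \cite{GILL}. As there, the first parameter of $K(u,t)$ is attached to the roots $\eps_i$ or $2\eps_i$. Put $\omega=(\frac12,\dots,\frac12)$, so that $\rho_{C_m}=\rho_{B_m}+\omega$ and $\rho_{B_m}=\rho_{D_m}+\omega$. The right side of \eqref{alt} is:
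\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{ll}
C_n^{(1)}:&K^{C_m}_{\widehat\la,\widehat\mu}(0,q),\\
A_{2n-1}^{(2)}:&K^{C_m}_{\widehat\la,\widehat\mu}(q),\\
A_{2n}^{(2)}:&K^{B_m}_{\widehat\la+\omega,\widehat\mu+\omega}(q,q^2),\\
A_{2n}^{(2,\dagger)}:&K^{D_m}_{\widehat\la+\omega,\widehat\mu+\omega}(q)+K^{D_m}_{\iota(\widehat\la+\omega),\widehat\mu+\omega}(q),\\
D_{n+1}^{(2)}:&(-1)^{|\widehat\la|+|\widehat\mu|}K^{B_m}_{\widehat\la,\widehat\mu}(-q,q^2).
\end{array}
\]
In the fourth line one of the two terms vanishes by parity. In the last line, the two values of $\xi$ extend the sum to all $w\in\mathsf W$, with the sign of the underlying permutation. Each sign change in $w$ alters the parity of the coordinate sum of $w(\widehat\la+\rho_{B_m})$, which produces the parameter $-q$. These are the polynomials of \cite{GILL}.

In type $A_{2n-1}^{(2,\dagger)}$ with $M=2m$ and $r=m$, we obtain $K^{D_m}_{\widehat\la,\widehat\mu}(q)$, plus $K^{D_m}_{\iota\widehat\la,\widehat\mu}(q)$ when $\widehat\la_m>0$. This is the polynomial of \cite{GILL}, read with characters of the full orthogonal group. When $U'\neq0$, the ring $\mathcal N$ is the ring of functions on the Springer resolution of $SO(U')$. The restriction of $\Gamma_\mu$ to $SO(U)$ is then the space of sections of a line bundle on the Springer resolution of $SO(U)$. Its multiplicities are the polynomials $K_{\widehat\la,\widehat\mu}(q)$ of type $D_m$ or $B_m$.

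\section{Worked examples}\label{s5}

\subsection{Type $C_n^{(1)}$}
Take $M=4$ and $\mu=2\omega_n$, so $\widehat\mu=0$. Here $\fz=\C\oplus\C^5$, and $\Gamma_\mu$ is the ring of functions on the quadric cone in $\C^5$. Its degree $j$ part is the simple $Sp_4$-module of highest weight $(j,j)$. Hence $W(2\omega_n)$ is $V(2\omega_{n-j})$ in degree $j$, for $0\le j\le n$, with $\omega_0=0$. For $n=2$ its dimension is $14+10+1=5^2$.

\subsection{Type $B_n^{(1)}$}
Take $M=2$ and $\mu=2\omega_n$, so $r=0$ and $P=O(2)$. Then $\cO=\C[z_+,z_-]/(z_+z_-)$, with $z_\pm$ of weight $\pm2$. The weights of $\Gamma_\mu^\flat$ are $\pm\frac12$ in degree $0$, and $\pm(2j\pm\frac12)$ in degree $j>0$. The functor $F$ sends the simple object of highest weight $i+\frac12$ to $\bigwedge^{n-i}\C^{2n+1}$. So $W(2\omega_n)$ is the sum of these modules for $0\le i\le n$, placed in degree $\lceil i/2\rceil$. Its dimension is $4^n$, that of the tensor square of the spin module.

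\section{Future work}\label{s6}
\begin{enumerate}
\item Corollary~\ref{cor} matches multiplicity spaces, but not bases. A quantum version of $F$ compatible with crystal bases would give a combinatorial form of it. We do not obtain one here.
\item Theorem~\ref{thmA} describes every layer of $\cC_a$, by means of groups $H$ of different ranks. It remains to describe geometrically how consecutive layers are glued.
\end{enumerate}

\end{document}
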